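\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\twr}{twr}
\DeclareMathOperator{\leaf}{leaf}
\DeclareMathOperator{\Exc}{Exc}

\title{A Tight Bound for Approximating Edge-Modification Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many edges must be added to or deleted from an $n$-vertex graph in order to destroy all induced copies of a fixed graph $H$? The regularity method approximates this number to within $\e n^2$ in polynomial time, at the price of a tower-type dependence on $1/\e$. The known hardness results only exclude an error of $n^{2-\delta}$.

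We show that the tower is unavoidable: there is a graph $H$ for which it is NP-hard to achieve an error of $cn^2/(\log^* n)^2$. This is best possible up to the exponent of $\log^* n$.
\end{abstract}

\section{Introduction}

Edge-modification problems ask for the least number of edge additions and deletions that give a graph a prescribed property. They have been studied at least since the work of Yannakakis~\cite{Ya}. Alon, Shapira and Sudakov~\cite{ASS} used the regularity lemma to approximate this number within $\e n^2$ for every monotone property. They also proved that for most such properties an error of $n^{2-\delta}$ is NP-hard to achieve, for every fixed $\delta>0$. The algorithm extends to hereditary properties, and Alon and Stav~\cite{AS} proved corresponding hardness results for several families of them.

These results leave a wide gap, already for the basic case of one forbidden induced subgraph. Write $\ed_H(G)$ for the number of modifications needed to make $G$ induced $H$-free, and $\twr(x)$ for a tower of $2$'s of height $\lfloor x\rfloor$. The regularity method takes time $\twr(\e^{-O(1)})\,n^{O(1)}$, so in polynomial time it saves only a power of $\log^* n$ over the trivial error $n^2$. The hardness results are consistent with saving any fixed power of $\log n$. For problems such as Max-Cut the tower is an artifact, and the weak regularity lemma of Frieze and Kannan~\cite{FK} removes it. Can it be removed here as well? Our main result says that it cannot.

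\begin{theo}[Main result]\label{theo:main}
There are a graph $H$ and a constant $c>0$ for which it is NP-hard to distinguish $n$-vertex graphs $G$ with $\ed_H(G)\le n^{2-c}$ from those with
$$\ed_H(G)\ge \frac{cn^2}{(\log^* n)^2}\;.$$
\end{theo}

Taking $\e=c/(3(\log^* n)^2)$ gives a lower bound for all approximation schemes, whether or not they use regularity.

\begin{coro}\label{coro:scheme}
There are a graph $H$ and $c'>0$ such that, unless $\mathrm{P}=\mathrm{NP}$, no algorithm approximates $\ed_H(G)$ to within $\e n^2$ in time $\twr(c'/\sqrt{\e})\cdot n^{O(1)}$.
\end{coro}

The matching upper bound follows from the work of Conlon and Fox~\cite{CF} by a standard argument; see~\cite{FN,HKLLS} for related estimation results.

\begin{prop}\label{prop:alg}
For every graph $H$ one can approximate $\ed_H(G)$ to within $\e n^2$ in deterministic time $\twr(\e^{-O(1)})\cdot n^{O(1)}$. In particular, an error of $n^2/(\log^* n)^{\Omega(1)}$ is achievable in polynomial time.
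\end{prop}

So for the hardest $H$ the threshold of approximability is $n^2/(\log^* n)^{\Theta(1)}$. We do not determine the exponent. Our graph $H$ is very large, and the proof relies on the copies being induced.

\subsection{Paper overview}

In Section~\ref{sec:define} we restate Theorem~\ref{theo:main} for graphs that must obey a finite list of local rules (Theorem~\ref{theo:rules}) and outline its proof. The proof occupies Section~\ref{sec:LB}. In Section~\ref{sec:single} we replace the rules by a single forbidden graph, and in Section~\ref{sec:alg} we prove Proposition~\ref{prop:alg}.

\paragraph{How is this paper related to earlier work?}
The guiding idea comes from the lower bound of Moshkovitz and Shapira~\cite{MS} for hypergraph regularity, which builds on Gowers~\cite{Go}. Their core lemma is a \emph{one-sided implication}. If a regular partition approximately refines a given partition of one side of their graph, then it approximately refines an exponentially larger partition of the other side. The errors on both sides are absolute constants, so the implication can be chained indefinitely. We prove an implication of this form for edited graphs in place of regular partitions (Lemma~\ref{lemma:core}).

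Several other ingredients are borrowed. The idea that a repair can be made to propagate through many scales appears in the recent counterexample to polynomial removal for ordered matrices~\cite{OAI}. Our tree code is modelled on the sum-check protocol~\cite{LFKN}. Claim~\ref{claim:share} is the three-party sharing used in ``MPC in the head'' proofs~\cite{IKOS,GMO}.

\section{Local Rules and Proof Overview}\label{sec:define}

\subsection{Preliminary definitions}

In a \emph{typed graph} every vertex has a type, taken from a fixed finite set. A \emph{rule} is a condition imposed on all tuples of some fixed number of vertices, not necessarily distinct. It may depend only on their types and on which of their pairs are adjacent.

\paragraph{The tree code.}
For $m\ge2$ let $\mathcal T_m$ be the rooted tree of height $m$ in which every node of height $h\ge1$ has $2^h$ children. Given $\sigma\in\{0,1\}^{2^m}$, we attach a string $\sigma|_\nu$ of length $2^h$ to every node $\nu$ of height $h$. The root gets $\sigma$. If $\nu$ has height $h\ge1$, we view $\sigma|_\nu$ as a pair $(\rho_1,\rho_2)$ of elements of the field of order $2^{2^{h-1}}$. Its children get $\rho_1+\lambda\rho_2$ for $2^h$ fixed distinct values of $\lambda$. These exist since $h\le 2^{h-1}$. Each leaf gets a single bit, and
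\begin{equation}\label{eq:two}
\text{if $\sigma$ and $\sigma'$ agree at two children of $\nu$, then they agree at $\nu$.}
\end{equation}

\paragraph{Positions.}
Put $Q=2^{m^2}$ and $A=\F_Q^5$. We call the elements of $A$ \emph{positions}. A node of $\mathcal T_m$ is described by its path from the root, a string of at most $m(m+1)/2$ bits. Appending a $1$ and then zeros, we regard nodes as elements of $\F_Q$. The first $m(m+1)/2$ bits of a position $a$ describe a leaf, denoted $\leaf(a)$. We write $\ip{a}{b}=\sum_{j=1}^5 a^{(j)}b^{(j)}\in\F_Q$.

\begin{fact}\label{fact:mix}
For all $f,g\colon A\to[0,1]$ and $\nu\in\F_Q$,
$$\E_{a,b}\,f(a)g(b)\mathbf 1[\ip ab=\nu]\ \ge\ \frac{\E f\cdot\E g}{Q}-\sqrt{\frac{\E f\cdot\E g}{Q^5}}\;.$$
\end{fact}
\begin{proof}
Expand the indicator in the additive characters $\chi$ of $\F_Q$. The trivial character gives the first term. For every other $\chi$ the matrix $(\chi(\ip ab))_{a,b}$ has orthogonal rows, so $|\E f(a)g(b)\chi(\ip ab)|\le\sqrt{\E f^2\cdot\E g^2/|A|}$.
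\end{proof}

\subsection{Formal statement of the main step}

We reduce from the following consequence of the PCP theorem, due to Petrank~\cite{Pe}. There is $\gamma>0$ such that it is NP-hard to distinguish $3$-colorable graphs $\Gamma$ from \emph{far} ones, in which every $3$-coloring leaves at least a $\gamma$-fraction of the edges monochromatic. Let $N=|V(\Gamma)|$. After deleting isolated vertices and taking disjoint copies, we may assume that $N$ is large and that all degrees lie between $1$ and $|E(\Gamma)|/\sqrt N$.

\begin{theo}\label{theo:rules}
There are a finite set of types, a finite list of rules, a constant $\xi>0$ and a polynomial-time algorithm with the following properties. Given $\Gamma$, the algorithm outputs an integer $N\le n_0\le N^3$ and a typed graph $G$ on $O(n_0\log^* N)$ vertices.
\begin{enumerate}
\item If $\Gamma$ is $3$-colorable, then by adding at most $n_0^2/\sqrt N$ edges to $G$ one obtains a graph that obeys all the rules and in which every type is an independent set.
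\item If $\Gamma$ is far, then every graph obtained from $G$ by editing at most $\xi n_0^2$ pairs and deleting at most $\xi n_0$ vertices violates a rule.
\end{enumerate}
\end{theo}

\subsection{The core construction and proof overview}

Suppose that the vertices of $G$ carry labels, and that edges record which labels are equal. With long labels these edges are very sparse, and an adversary who may edit $\xi n_0^2$ pairs can erase them all. Our rules will force most of them back. Once equality of $(\log N)$-bit labels is forced, it is easy to write rules that express $3$-colorability of $\Gamma$.

\paragraph{The one-sided implication.}
Assume that equality of strings of length $m^{O(1)}$ is already forced. We use this to force equality of strings of length $2^m$. The long strings are exposed through a dense bipartite graph that lists the leaves of their tree codes, and the adversary can change only a small part of this graph. The rules then climb the tree using~\eqref{eq:two}. After $O(\log^* N)$ such steps we reach length $\log N$.

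\paragraph{Why use inner products?}
The tree has unboundedly many layers. If each layer were handled by its own vertices, the adversary could afford to remove one. We therefore attach nodes to \emph{pairs}: two vertices with positions $a,b$ record whether their strings agree at the node $\ip ab$. By Fact~\ref{fact:mix}, every node is then spread evenly over all the vertices.

\paragraph{How do the rules see the positions?}
Positions are short strings, so the previous step lets us compare them for equality. To check more complicated conditions, we split the computation that verifies them among a bounded number of witness vertices. Each witness is uniformly distributed, so the adversary cannot aim at the witnesses of any particular condition.

\section{Proof of Theorem~\ref{theo:rules}}\label{sec:LB}

\subsection{The construction}

\paragraph{Set-up.}
Let $C$ be an absolute constant specified below, and let $m_1$ be a large constant. Put $m_{i+1}=\lfloor 2^{m_i/C}\rfloor$, and stop at the first index $s$ with $2^{m_s}\ge\log_2N$. Then lower $m_s$ to the least integer with this property. We have
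$$m_1<\dots<m_s\le\log_2\log_2N+1,\qquad m_{i+1}^C\le2^{m_i},\qquad s=O(\log^*N)\;.$$
Let $Q_i$ and $A_i$ be the objects $Q$ and $A$ for $m=m_i$.

The graph $G$ consists of $O(s)$ \emph{classes} of $n_0$ vertices each. Classes that play the same role at different scales have the same \emph{kind}, and the number of kinds is an absolute constant. Apart from the markers introduced at the end, every class has a \emph{level} in $[s+1]$. Each of its vertices $v$ has a \emph{label}, possibly empty, and positions $a_1(v)\in A_1,\dots,a_j(v)\in A_j$, where $j\ge1$ depends on the class. Within a class, all combinations of a label and positions occur equally often.

\paragraph{Gadgets.}
A \emph{gadget} of level $i\le s$ has three classes $X,Y,Z$ of level $i$, whose vertices have positions $a_1,\dots,a_i$. It also serves some classes of level greater than $i$, whose vertices are its \emph{clients}. Every client has positions $a_1,\dots,a_i$, and possibly more.

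Each client and each vertex of $Y\cup Z$ has a \emph{secret} $\sigma(v)$ in this gadget. This is a string of at most $2^{m_i}$ bits, which we pad with zeros. The secret has the same distribution in $Y$, in $Z$ and in every client class, and it is independent of $a_1,\dots,a_i$. In $Y$ and $Z$ it is determined by the label.

The clients and the vertices of $Z$ are the \emph{left vertices} of the gadget. Writing $a(v)$ for $a_i(v)$, we put the following edges in $G$.
\begin{itemize}
\item A left vertex or a vertex of $Y$, say $u$, is adjacent to $x\in X$ iff $\sigma(u)|_{\leaf(a(x))}=1$.
\item A left vertex $u$ is adjacent to $y\in Y$ iff $\nu=\ip{a(u)}{a(y)}$ is a node of $\mathcal T_{m_i}$ and $\sigma(u)|_\nu=\sigma(y)|_\nu$.
\item A client $u$ is adjacent to $z\in Z$ iff $\sigma(u)=\sigma(z)$.
\end{itemize}

A \emph{$\nu$-path} from a left vertex $u$ to $v\in Y$ is a walk $u,y,z,v$ with $y\in Y$ and $z\in Z$, such that the positions of every two consecutive vertices have inner product $\nu$. For each gadget we would like to impose the following three conditions.
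\begin{enumerate}
\item[(R1)] Let $u$ be a left vertex, $v\in Y$ and $x\in X$, with $\ip{a(u)}{a(v)}=\leaf(a(x))$. If $x$ is adjacent to both or to neither of $u,v$, then $uv$ is an edge.
\item[(R2)] Let $u$ be a left vertex, $v,y\in Y$ and $z\in Z$, and suppose that $\nu=\ip{a(u)}{a(v)}$ is an inner node. Suppose that for each of the pairs $(u,y)$, $(z,y)$, $(z,v)$ there are distinct children $\nu',\nu''$ of $\nu$ such that the pair is joined by a $\nu'$-path and by a $\nu''$-path. Then $uv$ is an edge.
\item[(R3)] Let $\nu$ be the root. If a client $u$ and a vertex $z\in Z$ are joined by $\nu$-paths to the same vertex of $Y$, then $uz$ is an edge.
\end{enumerate}
All three hold in $G$. Indeed, the ends of a $\nu$-path in $G$ have secrets that agree at $\nu$, and for (R2) we also use~\eqref{eq:two}.

These conditions are not yet rules, because they refer to positions. Each of them involves $t\le16$ vertices $v_1,\dots,v_t$. Its premise consists of adjacency requirements together with a \emph{test} $\Phi(a(v_1),\dots,a(v_t))$, and $\Phi$ is computed by a Boolean circuit of size $m_i^{O(1)}$.

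\paragraph{Witnesses.}
Fix a level $2\le i\le s$ and one of the three tests $\Phi$. Introduce a variable for each input bit and each gate of its circuit. We obtain a polynomial map $P$ of degree at most $2$ over $\F_2$, and projections $\pi_1,\dots,\pi_t$ onto the input blocks, such that
$$\Phi(b_1,\dots,b_t)\iff \text{there is $w$ with $P(w)=0$ and $\pi_l(w)=b_l$ for all $l$.}$$
Every monomial of $P(w_0+w_1+w_2)$ involves at most two of $w_0,w_1,w_2$. Hence we can write
$$P(w_0+w_1+w_2)=\sum_{r\in\mathbb Z_3}P_r(w_r,w_{r+1})\;.$$

We add \emph{witness classes} $W_0,W_1,W_2,J_1,\dots,J_t$ of level $i$, with positions $a_1,\dots,a_{i-1}$. A label in $W_r$ is a triple $(w,w',\mu)$, where $w,w'$ lie in the domain of $P$ and $\mu$ lies in its target space. A label in $J_l$ is a pair $(\alpha,\alpha')\in A_i^2$. Given one vertex from each witness class and vertices $v_1,\dots,v_t$, we make the following \emph{comparisons}, for all $r$ and $l$:
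\begin{enumerate}
\item[(C1)] $(w',\mu+P_r(w,w'))$ on $W_r$ with $(w,\mu)$ on $W_{r+1}$;
\item[(C2)] $\pi_l(w+w')$ on $W_0$ with $\alpha'$ on $J_l$;
\item[(C3)] $\pi_l(w')$ on $W_1$ with $\alpha+\alpha'$ on $J_l$;
\item[(C4)] $\alpha$ on $J_l$ with $a_i(v_l)$.
\end{enumerate}
Each compared quantity is uniformly distributed over its class. We choose $C$ so that each has at most $m_i^C$ bits. The proof of the next claim is deferred to Subsection~\ref{subsec:deferred}.

\begin{claim}\label{claim:share}
If all the comparisons are equalities, then $\Phi(a_i(v_1),\dots,a_i(v_t))$ holds. Conversely, if $\Phi(a_i(v_1),\dots,a_i(v_t))$ holds, then there is a random choice of witness labels for which all the comparisons are equalities, the label in each $W_r$ is uniform, and the label in each $J_l$ is uniform subject to $\alpha=a_i(v_l)$.
\end{claim}

\paragraph{The instance.}
At level $s+1$ there are five classes $D,T_0,T_1,T_2,T_3$, with positions $a_1,\dots,a_s$. Their labels are the ordered edges of $\Gamma$, each having a tail and a head. Here we make five comparisons: the tail on $T_0$ is compared with the tail on each of $T_1,T_2,T_3$, with the tail on $D$, and with the head on $D$.

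\paragraph{The list of gadgets.}
Each comparison (C1)--(C3) at level $i$ gets its own gadget of level $i-1$. Each of the five instance comparisons gets its own gadget of level $s$. The clients of such a gadget are the two classes being compared, and their secrets are the compared quantities. In the instance gadgets, $Y$ and $Z$ are labelled by ordered edges of $\Gamma$, and the secret is the tail.

The comparisons (C4) at level $i$ are handled by two \emph{position gadgets} of level $i-1$. Every class that has the position $a_i$ is a client of exactly one of them, with secret $a_i$. The second position gadget serves the classes that belong to first position gadgets, and the first serves all the others. In addition, the classes $J_l$ of level $i$ are clients of both, with secret $\alpha$. We use two gadgets so that no edge joins two vertices of the same kind.

A comparison between two vertices is \emph{confirmed} if they have a common neighbor in the class $Z$ of its gadget. For (C4) this means the position gadget that serves $v_l$. In $G$, a comparison is confirmed iff it is an equality.

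\paragraph{Markers and types.}
For $i\in[s]$ and $d\in\{-2,\dots,2\}$ we add a \emph{marker class} $M_{d,i}$, whose kind is $d$. Two markers of different kinds are adjacent iff they have the same index $i$. A vertex of level $j$ is adjacent to $M_{d,i}$ iff $d=\max\{-2,\min\{2,j-i\}\}$. There are no other edges in $G$.

The \emph{type} of a marker records its kind and whether its index is $1$. The type of any other vertex records its kind and $a_1$. There are finitely many types, since $m_1$ is a constant.

\paragraph{The rules.}
Five mutually adjacent markers of $G$ specify an index $i$. From the type of a vertex and its adjacency to these markers, one can tell whether it belongs to a given gadget class of level $i$ or $i-1$, or to a given witness class of level $i$. One can also tell whether it is a client of a given gadget of level $i$. So we may quantify over five such markers and impose (R1)--(R3) on all gadgets of level $i$, handling the tests as follows.
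\begin{itemize}
\item If $i=1$, the test is read off from the types.
\item If $i\ge2$, the test is replaced by the premise that there are witnesses for which all of (C1)--(C4) are confirmed.
\end{itemize}
This gives finitely many rules, independent of $\Gamma$. We add two more.
\begin{enumerate}
\item[(R4)] If $t_j\in T_j$ for $0\le j\le3$, and the comparisons of $t_0$ with $t_1,t_2,t_3$ are confirmed, then $t_0t_j$ is an edge for some $j\in\{1,2,3\}$.
\item[(R5)] Let $d\in D$ and $t_0,t_0'\in T_0$. Suppose that the comparison of $t_0$ with the tail of $d$ and that of $t_0'$ with the head of $d$ are confirmed. Then there is no $j\in\{1,2,3\}$ such that both $t_0$ and $t_0'$ have neighbors in $T_j$.
\end{enumerate}

Apart from an edge of $\Gamma$, the label and positions of a vertex consist of at most $\ell=(\log\log N)^{O(1)}$ bits. So we may take $n_0=2^{\ell+1}|E(\Gamma)|$, which lies between $N$ and $N^3$. All the fields used have order $O(N)$, and $G$ can be constructed in polynomial time.

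\subsection{Key inductive proof}

\paragraph{Set-up.}
Let $\eta>0$ be a small constant. Throughout this subsection and the next, the $O(\cdot)$ notation hides constants that depend only on the list of kinds, and not on $\eta$, $m_1$ or $N$. We take $m_1$ so large that $\sum_i1/Q_i\le\eta$, and put $\xi=\eta^3/10$.

Let $G'$ be obtained from $G$ by editing at most $\xi n_0^2$ pairs and deleting at most $\xi n_0$ vertices, and suppose that $G'$ obeys all the rules. Pick a random representative of each marker class. With probability at least $1-2\xi$, none of them is deleted and no two form an edited pair. The expected number of vertices that form an edited pair with a representative is at most $2\xi n_0$. We fix a choice for which the first event holds and there are at most $4\xi n_0$ such vertices.

Call a vertex \emph{dirty} if it is deleted, or forms an edited pair with a representative, or lies in more than $\eta n_0$ edited pairs. Otherwise it is \emph{clean}. The total number of dirty vertices is at most $(5+2/\eta)\xi n_0\le\eta^2n_0$. The representatives identify the levels of clean vertices correctly, so the rules apply to clean vertices as intended.

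A secret $\sigma$ of a gadget $g$ of level $i$ is \emph{bad} if in $Y$, in $Z$, or in some client class of level $i+1$, more than an $\eta$-fraction of the vertices with secret $\sigma$ are dirty. Let $b(g)$ be the probability that a secret of $g$ is bad. Each class is examined for only $O(1)$ gadgets, so by Markov's inequality
\begin{equation}\label{eq:bad}
\sum_g b(g)=O(\eta)\;,
\end{equation}
where the sum is over all gadgets of all levels.

By induction on $i$, we will construct a set $\Exc(g,\sigma)\subseteq A_i$ of density at most $1/Q_i$, for every gadget $g$ of level $i$ and every secret $\sigma$ that is not bad. Given these sets for the levels below $i$, call $(a_1,\dots,a_i)$ \emph{admissible} if for every $j<i$ and both position gadgets $g$ of level $j$,
$$a_{j+1}\text{ is not a bad secret of }g\quad\text{and}\quad a_j\notin\Exc(g,a_{j+1})\;.$$
By~\eqref{eq:bad} and the choice of $m_1$,
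\begin{equation}\label{eq:adm}
\text{a uniform sequence $(a_1,\dots,a_i)$ is admissible with probability $1-O(\eta)$.}
\end{equation}
This bound does not deteriorate with $i$.

A vertex is \emph{$i$-placed} if it is clean and its first $i$ positions form an admissible sequence. A client $u$ of a gadget $g$ of level $i$ is \emph{pinned in $g$} if it is $i$-placed, its secret $\sigma$ is not bad, and $a_i(u)\notin\Exc(g,\sigma)$. By~\eqref{eq:bad} and~\eqref{eq:adm},
\begin{equation}\label{eq:pinned}
\text{all but an $O(\eta)$-fraction of each client class of $g$ is pinned in $g$.}
\end{equation}

\begin{lemma}[Core lemma]\label{lemma:core}
Let $g$ be a gadget of level $i$, and let $\sigma$ be a secret of $g$ that is not bad. Then there are a set $\Exc(g,\sigma)\subseteq A_i$ of density at most $1/Q_i$ and a clean vertex $z_\sigma\in Z$ that is adjacent in $G'$ to every pinned client with secret $\sigma$.
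\end{lemma}

In particular, a comparison between two pinned vertices with equal secrets is confirmed in $G'$ by a clean vertex.

\begin{proof}
We use induction on $i$. The induction hypothesis enters only through the following claim.

\begin{claim}\label{claim:tests}
Conditions (R1)--(R3) hold in $G'$ for all tuples of $i$-placed vertices.
\end{claim}
\begin{proof}
For $i=1$ this is what the rules say. Let $i\ge2$, and let $v_1,\dots,v_t$ be $i$-placed vertices that satisfy the test $\Phi$. It suffices to find clean witnesses for which all comparisons are confirmed by clean vertices.

By admissibility, each $v_l$ is pinned in the position gadget of level $i-1$ that serves it. Choose labels as in Claim~\ref{claim:share}, and for each label choose a uniformly random vertex that carries it.

The vertex from $W_r$ is uniform in its class. By~\eqref{eq:pinned}, with probability $1-O(\eta)$ it is pinned in all the gadgets of level $i-1$ that serve it.

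The vertex from $J_l$ is uniform subject to $\alpha=a_i(v_l)$. This value is not a bad secret of either position gadget, so the vertex is dirty with probability at most $\eta$. Its other secrets, $\alpha'$ and $\alpha+\alpha'$, are uniform, and its positions are uniform and independent of its label. Hence with probability $1-O(\eta)$ it is also pinned in all the gadgets of level $i-1$ that serve it.

There are at most $19$ witnesses, so for small $\eta$ some choice makes all of them pinned. All the comparisons are equalities, and the induction hypothesis confirms them.
\end{proof}

From now on we write $m,Q,a(v)$ for $m_i,Q_i,a_i(v)$, and ``placed'' for ``$i$-placed''. Apart from the vertices of $X$, we consider only vertices with secret $\sigma$. Let $Y_\sigma\subseteq Y$ and $Z_\sigma\subseteq Z$ be the sets of these vertices. Positions are uniform in both sets. Since $\sigma$ is not bad, \eqref{eq:adm} shows that all but an $O(\eta)$-fraction of each of $Y_\sigma$, $Z_\sigma$ and $X$ is placed.

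We make the following definitions by induction on the height of a node $\nu$.
\begin{itemize}
\item If $\nu$ is a leaf, then $u$ is \emph{good} at $\nu$ if $u$ is placed and at least $3/4$ of the vertices $x\in X$ with $\leaf(a(x))=\nu$ are placed and form an unedited pair with $u$.
\item If $\nu$ is an inner node, then $u$ is \emph{good} at $\nu$ if it is linked at two children of $\nu$.
\item Let $\beta(\nu)$ be the fraction of $Y_\sigma$ that is not good at $\nu$, plus the fraction of $Z_\sigma$ that is not good at $\nu$. The node $\nu$ is \emph{strong} if $\beta(\nu)<1/10$.
\item A position $a$ is \emph{exceptional} at a strong node $\nu$ if, in $Y_\sigma$ or in $Z_\sigma$, the vertices $v$ that are good at $\nu$ and satisfy $\ip a{a(v)}=\nu$ make up less than a $1/(4Q)$-fraction.
\item A vertex $u$ is \emph{linked} at $\nu$ if $\nu$ is strong, $u$ is good at $\nu$, and $a(u)$ is not exceptional at $\nu$.
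\end{itemize}
Note that good vertices are placed.

Suppose that the positions that are exceptional at $\nu$ on account of $Y_\sigma$ have density $\theta$. Apply Fact~\ref{fact:mix} to the indicator of these positions and to the function giving the proportion of good vertices of $Y_\sigma$ at each position. This yields $\theta/(4Q)\ge\theta/(2Q)-\sqrt{\theta/Q^5}$, so $\theta\le16Q^{-3}$. The same holds for $Z_\sigma$. Thus at most a $32Q^{-3}$-fraction of the positions are exceptional at $\nu$.

Let $\Exc(g,\sigma)$ be the set of positions that are exceptional at some node. There are at most $Q$ nodes, so its density is at most $32Q^{-2}\le1/Q$.

\begin{claim}\label{claim:climb}
Let $u$ be a left vertex with secret $\sigma$, let $v\in Y_\sigma$, and let $\nu$ be a node.
\begin{enumerate}
\item[(a)] If $u,v$ are good at $\nu$ and $\ip{a(u)}{a(v)}=\nu$, then $uv$ is an edge of $G'$.
\item[(b)] If $u,v$ are linked at $\nu$, then they are joined in $G'$ by a $\nu$-path of placed vertices.
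\end{enumerate}
\end{claim}
\begin{proof}
We first show that (a) implies (b) at the same node. The good vertices $y\in Y_\sigma$ with $\ip{a(u)}{a(y)}=\nu$ have density at least $1/(4Q)$. So do the good vertices $z\in Z_\sigma$ with $\ip{a(z)}{a(v)}=\nu$. Since $1/(16Q^2)>Q^{-3}$, Fact~\ref{fact:mix} gives such $y$ and $z$ with $\ip{a(z)}{a(y)}=\nu$. By (a), the sequence $u,y,z,v$ is a $\nu$-path.

We prove (a) by induction on the height. If $\nu$ is a leaf, then some placed $x\in X$ with $\leaf(a(x))=\nu$ forms an unedited pair with both $u$ and $v$. As $u$ and $v$ have the same secret, $x$ is adjacent to both or to neither, and (R1) applies by Claim~\ref{claim:tests}.

If $\nu$ is an inner node, then $u$ is linked at two children $\nu_1,\nu_2$, and $v$ is linked at two children $\nu_3,\nu_4$. These nodes are strong. At each of them, less than a $(1/10+32Q^{-3})$-fraction of $Y_\sigma$ is not linked, and likewise for $Z_\sigma$. Hence some $y\in Y_\sigma$ and $z\in Z_\sigma$ are linked at all four. By (b), the pairs $(u,y)$ and $(z,y)$ are joined by $\nu_1$- and $\nu_2$-paths, and $(z,v)$ is joined by $\nu_3$- and $\nu_4$-paths. Now (R2) applies.
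\end{proof}

\begin{claim}\label{claim:root}
Every placed vertex $u$ with secret $\sigma$ and $a(u)\notin\Exc(g,\sigma)$ is linked at the root.
\end{claim}
\begin{proof}
Put $\psi(\nu)=\min\{1,10\beta(\nu)\}$, so that $\psi(\nu)=1$ exactly when $\nu$ is not strong. Put $\delta=640Q^{-3}$. Let $\nu$ be an inner node with $q$ children, and use a bar to denote the average over these children. We claim that
\begin{equation}\label{eq:psi}
\psi(\nu)\le\frac q{q-1}\big(\overline\psi+\delta\big)\;.
\end{equation}
Write $S=q(\overline\psi+\delta)$. If $S\ge q-1$ there is nothing to prove. Otherwise, the number $k$ of children that are not strong satisfies $k\le S<q-1$. A vertex that is not good at $\nu$ fails to be linked at $q-k-1$ or more strong children. At a strong child $\nu'$, the unlinked fractions of $Y_\sigma$ and $Z_\sigma$ sum to at most $\beta(\nu')+64Q^{-3}=(\psi(\nu')+\delta)/10$. Therefore
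$$10\beta(\nu)\le\frac{S-k}{q-1-k}\le\frac S{q-1}\;,$$
which proves~\eqref{eq:psi}.

Now let $\psi_u(\nu)=\psi(\nu)$ if $u$ is linked at $\nu$, and $\psi_u(\nu)=1$ otherwise. Then $\psi_u\ge\psi$, and $\psi_u$ also satisfies~\eqref{eq:psi}. This is immediate when $\psi_u(\nu)=\psi(\nu)$. In the remaining case $\nu$ is strong and $u$ is not good at $\nu$, so $\psi_u=1$ on at least $q-1$ children. Since $\prod_{h\ge1}(1-2^{-h})^{-1}<4$, iterating gives
$$\psi_u(\text{root})\le4\big(\E_{\nu\text{ leaf}}\,\psi_u(\nu)+m\delta\big)\;.$$

A placed vertex forms an edited pair with at most an $\eta$-fraction of $X$, and only an $O(\eta)$-fraction of $X$ is not placed. So every placed vertex is good at all but an $O(\eta)$-fraction of the leaves. Averaging over $Y_\sigma$ and $Z_\sigma$ shows that $\psi$ has mean $O(\eta)$ on the leaves. Applying the same bound to $u$ shows that $\psi_u$ does too. Finally, $m\delta\le1/Q\le\eta$. Thus $\psi_u(\text{root})=O(\eta)<1$, which means that $u$ is linked at the root.
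\end{proof}

By Claim~\ref{claim:root}, some $y\in Y_\sigma$ and some $z_\sigma\in Z_\sigma$ are linked at the root, and so is every pinned client $u$ with secret $\sigma$. By Claim~\ref{claim:climb}(b) and (R3), $uz_\sigma$ is an edge of $G'$. This completes the induction.
\end{proof}

\subsection{Putting everything together}

\begin{proof}[Proof of Theorem~\ref{theo:rules}]
Suppose that $\Gamma$ has a proper $3$-coloring. For $j\in\{1,2,3\}$, join $t_0\in T_0$ to $t_j\in T_j$ whenever they have the same tail and this tail has color $j$. By the assumption on the degrees, this adds at most $n_0^2/\sqrt N$ edges. Every type remains an independent set.

In the resulting graph a comparison is confirmed only if it is an equality. So (R4) and (R5) hold. By the first part of Claim~\ref{claim:share}, witnesses exist only for tests that are true. Since (R1)--(R3) hold in $G$, the corresponding rules hold as well. This proves item~1.

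For item~2, suppose that $G'$ is as in the previous subsection. Call a vertex of level $s+1$ \emph{usable} if it is pinned in every instance gadget that serves it. By~\eqref{eq:pinned}, all but an $O(\eta)$-fraction of each of the five classes is usable.

Call $x\in V(\Gamma)$ \emph{covered} if each $T_j$ contains a usable vertex $t_j(x)$ with tail $x$. By Lemma~\ref{lemma:core} and (R4), for every covered $x$ there is $j\in\{1,2,3\}$ such that $t_0(x)t_j(x)$ is an edge of $G'$. Give $x$ such a color $j$, and color the uncovered vertices arbitrarily.

All but an $O(\eta)$-fraction of the ordered edges of $\Gamma$ have both ends covered and are the label of a usable vertex of $D$. By Lemma~\ref{lemma:core} and (R5), none of these edges is monochromatic. If $\eta$ is small enough compared with $\gamma$, then $\Gamma$ is not far.
\end{proof}

\subsection{Deferred proof: the witnesses}\label{subsec:deferred}

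\begin{proof}[Proof of Claim~\ref{claim:share}]
Suppose that all the comparisons are equalities. By (C1), the labels in $W_r$ have the form $(w_r,w_{r+1},\mu_r)$ with $\mu_{r+1}=\mu_r+P_r(w_r,w_{r+1})$. Summing over $r$ shows that $w^*=w_0+w_1+w_2$ satisfies $P(w^*)=0$. By (C2)--(C4), we have $\pi_l(w^*)=a_i(v_l)$ for all $l$. Hence $\Phi$ holds.

Conversely, suppose that $\Phi$ holds, and fix $w^*$ with $P(w^*)=0$ and $\pi_l(w^*)=a_i(v_l)$ for all $l$. Choose $w_0,w_1,\mu_0$ uniformly and independently. Put $w_2=w^*+w_0+w_1$ and $\mu_{r+1}=\mu_r+P_r(w_r,w_{r+1})$. This is consistent around the cycle because $P(w^*)=0$.

Use the label $(w_r,w_{r+1},\mu_r)$ in $W_r$ and the label $(a_i(v_l),\pi_l(w_0+w_1))$ in $J_l$. Then all the comparisons are equalities. Any two of $w_0,w_1,w_2$ are uniform and independent, and each $\mu_r$ is uniform given them. So the labels have the stated distributions.
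\end{proof}

\section{From Rules to a Single Forbidden Graph}\label{sec:single}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Let $F_1,\dots,F_r$ be all the typed graphs spanned by tuples that violate a rule of Theorem~\ref{theo:rules}. A typed graph obeys the rules iff it contains no $F_j$ as an induced subgraph with the correct types. Let $p$ be the number of types, let $h=\max_j|V(F_j)|$, and put $R=rp+p+h+2$. Assign distinct numbers $c(j,\tau)\in[rp]$ to the pairs consisting of an index $j\in[r]$ and a type $\tau$.

The graph $H$ is obtained from the disjoint union of $F_1,\dots,F_r$ and a clique of order $R$. We join each vertex of type $\tau$ in $F_j$ to the first $c(j,\tau)$ vertices of the clique, and then forget the types.

Given the typed graph $G$, we build an ordinary graph $\widehat G$ by adding the following classes of size $n_0$ for each $j\in[r]$.
\begin{itemize}
\item An \emph{anchor} $K_j$, which is a complete $R$-partite graph with ordered classes. Each vertex of $G$ of type $\tau$ is joined to the first $c(j,\tau)$ classes of $K_j$.
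\item For each $j'\ne j$, a \emph{dummy} blow-up of $F_{j'}$. Each of its vertices of type $\tau$ is joined to the first $c(j',\tau)$ classes of $K_j$.
\end{itemize}
No other edges are added. The order $n$ of $\widehat G$ satisfies $N\le n_0\le n=O(n_0\log^*N)$, and $n\le N^4$.

Suppose that $\Gamma$ is $3$-colorable, and add the edges given by item~1 of Theorem~\ref{theo:rules}. We claim that the resulting graph has no induced copy of $H$. A clique that contains a vertex outside the anchors has at most $\max\{p,h\}$ such vertices and at most $rp$ anchor vertices. So every clique of order $R$ is a transversal of some anchor $K_j$.

The only vertices with exactly $c(j,\tau)$ neighbors in such a transversal are the vertices of $G$ of type $\tau$. An induced copy of $H$ would therefore give an induced copy of $F_j$ with the correct types, contrary to item~1. Hence $\ed_H(\widehat G)\le n_0^2/\sqrt N\le n^{2-1/8}$.

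Suppose now that $\Gamma$ is far, and that editing at most $\xi n_0^2/4$ pairs makes $\widehat G$ induced $H$-free. Pick a random representative of each new class. Two representatives form an edited pair with probability at most $\xi/4$. The expected number of vertices of $G$ that form an edited pair with a representative is at most $\xi n_0/4$. So we can fix a choice with no edited pair among the representatives and at most $\xi n_0$ such vertices. Delete these vertices.

By item~2 of Theorem~\ref{theo:rules}, what remains of the edited $G$ contains an induced copy of some $F_j$ with the correct types. Together with the representatives of $K_j$ and of its dummy blow-ups, this copy spans an induced $H$, a contradiction. Hence
$$\ed_H(\widehat G)>\xi n_0^2/4=\Omega\big(n^2/(\log^*n)^2\big)\;.\qedhere$$
\end{proof}

\section{A Matching Algorithm}\label{sec:alg}

A \emph{template} on $[t]$ marks every unordered pair $i,j\in[t]$, with $i=j$ allowed, as an edge, a non-edge or free. It is \emph{$H$-free} if every map $V(H)\to[t]$ sends some edge of $H$ to a non-edge, or some non-edge of $H$ to an edge. The \emph{cost} of a map from $V(G)$ to a template is the number of pairs of $G$ that contradict their mark.

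The proof of the induced removal lemma by Conlon and Fox~\cite[Section~1.3]{CF} gives the following statement.

\begin{fact}\label{fact:CF}
For every $H$ and $0<\e<1/2$ there is $t=\twr(\e^{-O(1)})$ such that every induced $H$-free graph on $n\ge t$ vertices has a map of cost at most $\e n^2$ to an $H$-free template on at most $t$ points.
\end{fact}

\begin{proof}[Proof of Proposition~\ref{prop:alg}]
If $n<t$ we use exhaustive search. Otherwise, let $\kappa$ be the least cost of a map from $V(G)$ to an $H$-free template on at most $t$ points. Correcting the pairs that contradict their marks produces an induced $H$-free graph, so $\ed_H(G)\le\kappa$. Applying Fact~\ref{fact:CF} to a closest induced $H$-free graph gives $\kappa\le\ed_H(G)+\e n^2$.

To approximate $\kappa$, compute a Frieze--Kannan partition of $G$ with error $\e/t^2$, using the deterministic algorithm of~\cite{DKMRS}. Up to $O(\e n^2)$, the cost of a map is determined by the densities between the parts and by the proportions in which the map splits each part. We try all $H$-free templates and all choices of these proportions, up to precision $\e/t$. The running time is $n^{O(1)}$ times a tower of bounded height in $t/\e$. Rescaling $\e$ completes the proof.
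\end{proof}

\end{document}
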